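\documentclass[11pt,twoside]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem{case}{Case}
\newtheorem{step}{Step}

\newcommand{\eps}{\varepsilon}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cC}{\mathcal C}
\newcommand{\cW}{\mathcal W}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\bC}{\mathbb C}
\newcommand{\bN}{\mathbb N}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}

\title[Chain conditions for Seshadri constants]
{Boundedness and Chain Conditions for Seshadri Constants}
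\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

\begin{say}
Let $L$ be a nef divisor on a complex projective variety $X$. Its Seshadri
constant $\eps(L,x)$ is the infimum of $L\cdot C/\mult_xC$ over the curves
through $x$, and $\eps(L;1)$ denotes the value at a very general point.
On smooth surfaces, with $L$ an ample Cartier divisor, these numbers obey the
following restrictions.
\begin{enumerate}
\item The numbers $\eps(L;1)$ contain no infinite strictly decreasing
sequence. This follows from the Hodge index theorem and the inequality
$C^2\ge m(m-1)$ of Ein and Lazarsfeld \cite{EL} for curves with a moving
$m$-fold point.
\item In a family of polarized surfaces of degree $d$, the numbers $\eps(L,x)$
can accumulate only at $\sqrt d$, and only from below (Oguiso \cite{Og}; see
also \cite{HR}).
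\item If $L-K_X$ is nef and $\eps(L,x)<1$, then $\eps(L,x)=1-1/m$ for an
integer $m$ (Bauer and Szemberg \cite{BS}).
\end{enumerate}
Our purpose is to establish restrictions of this kind in every dimension.
\end{say}

\begin{say}
The proofs of these facts use that a curve on a surface is a divisor. Ro\'e and
Ross \cite[2.7]{RR} point out that the method behind (2) does not seem to
extend to higher dimension. There one knows that some power $\eps(L,x)^k$ with
$k\le n=\dim X$ is rational \cite{CP,St}, and that $\eps(L;1)\ge 1/n$
\cite{EKL}, with refinements in \cite{Na,HK,AI,Bal}. These results leave open
whether the numbers $\eps(L;1)$ are dense in an interval.

We show that they satisfy the descending chain condition (D.C.C.). Inside one
bounded family such a statement follows from the openness of ampleness. Here,
however, neither the volume of $L$ nor the canonical class of $X$ is bounded.
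What can be bounded is the degree of a subvariety which computes the constant.
\end{say}

\begin{say}\label{results}
Fix the dimension $n$. We prove the following.
\begin{enumerate}
\item Let $\mathcal S(n)$ be the set of the numbers $\eps(L;1)$, where $X$ is
any projective variety of dimension $n$ and $L$ is any nef and big Cartier
divisor. Then $\mathcal S(n)$ is a D.C.C. set (theorem~\ref{dcc}).
\item Fix an integer $a\ge0$. Let $\mathcal S(n,a)$ be the set of the numbers
$\eps(L,x)$, where $X$ is smooth, $L$ is an ample Cartier divisor with $aL-K_X$
nef, and $x\in X$ is \emph{any} point. Then $\mathcal S(n,a)$ is a D.C.C. set
(theorem~\ref{dcc}).
\item Each of these sets misses the intervals
$\bigl(p/q,\ p/q+(2pq)^{-c}\bigr]$ for all $p,q\in\bN$, where $c$ depends only
on $n$, respectively on $n$ and $a$. Each has order type at most $\omega^n$
(theorems~\ref{effective} and~\ref{accumulation}).
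\item Fix a D.C.C. set $\cC\subset[0,1]\cap\bQ$. Consider the log canonical
pairs $(X,B)$ of dimension $n$ with coefficients in $\cC$ and with $K_X+B$ nef
and big. The degrees $(K_X+B)^{\dim W}\cdot W$ of the subvarieties $W$ in
covering families form a D.C.C. set (theorem~\ref{degrees}). So do the numbers
$\eps(K_X+B;1)$ (corollary~\ref{lc seshadri}).
\item In each of the situations (1), (2) and (4), a Seshadri constant equal to
$e$ is computed by a subvariety whose degree and multiplicity are bounded in
terms of $e$ and the fixed data.
\end{enumerate}
Statement (2) covers ample adjoint divisors, and all polarizations of Fano
manifolds, Calabi--Yau manifolds and abelian varieties. For $W=X$, statement
(4) is the D.C.C. for volumes, due to Alexeev \cite{Al} for surfaces and to
Hacon, McKernan and Xu \cite{HMX14} in general.
\end{say}

\begin{say}
The central result is theorem~\ref{main}. We start with a curve which almost
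computes the Seshadri constant and enclose it in smaller and smaller
subvarieties, keeping their equations under control. Differentiation in the
parameter of a general point is the idea of \cite{EKL}, and is close to
Faltings' product theorem \cite{Fa}. Cutting down by multiplier ideals goes
back to Angehrn and Siu \cite{AS}. Multiplier ideals normally bring in a twist
by $K_X$, over which we have no control. In theorem~\ref{multiplier} we remove
this twist by Viehweg's fibre product trick \cite{Vi}. Lemma~\ref{multiplicity}
then bounds the multiplicity of a subvariety without a bound on the volume
of~$L$.

Section~\ref{lc section} rests on \cite{HMX13,HMX14,HMX18}. It also uses two
techniques of \cite[\S8]{Al}: lowering coefficients along a sequence, and
comparing the members of a subsequence on a bounded birational model.
\end{say}

\section{Definitions and known facts}

\begin{say}
The ground field is $\bC$, and $\bN$ is the set of positive integers. Let $L$ be
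a nef $\bQ$-Cartier divisor. Every effective cycle $W$ of dimension $w$
satisfies
\begin{equation}\label{basic}
L^w\cdot W\ \ge\ \eps(L,x)^w\mult_xW,
\end{equation}
see \cite[5.1.9]{La}. A subvariety $W\ni x$ of positive dimension
\emph{computes} $\eps(L,x)$ if equality holds. If equality holds for a cycle of
positive dimension through $x$, then each of its components through $x$
computes $\eps(L,x)$.

The number $\eps(L;1)$ is unchanged when $X$ is replaced by a resolution. If
$L$ is nef, big and Cartier, then $\eps(L;1)\ge1/n$ by \cite{EKL}.
\end{say}

\begin{say}\label{known}
We write $\cJ(\fb^{\,c})$ for the multiplier ideal of a nonzero ideal $\fb$ on
a smooth variety. We use the following two facts.
\begin{enumerate}
\item Let $T$ be smooth and affine with trivial canonical class, possibly a
point. Let $X$ be smooth and projective of dimension $n$, and let $M$, $D$, $H$
be divisors on $X$ with $H$ very ample and $D-cM$ ample. If
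$\fb\subset\cO_{T\times X}$ is generated by sections of the pullback of $M$,
then $\cJ(\fb^{\,c})\otimes\cO(K_X+D+nH)$ is globally generated. This is Nadel
vanishing together with Castelnuovo--Mumford regularity, both relative to $T$
\cite[\S9.4]{La}.
\item On a product of smooth varieties, $\cJ((\fb_1\fb_2)^c)$ is the exterior
product of $\cJ(\fb_1^{\,c})$ and $\cJ(\fb_2^{\,c})$ when $\fb_1$ and $\fb_2$
come from the two factors \cite[9.5.22]{La}. By base change this holds over any
field of characteristic zero.
\end{enumerate}
\end{say}

\section{Examples}

\begin{exmp}
In \ref{results}(2) the condition on $K_X$ cannot be dropped. Without it, every
positive rational number occurs at a special point \cite[2.1]{BS}. Very
ampleness is no substitute: for each $d\ge4$ there is a smooth surface of
degree $d$ in projective space with a point at which
$\eps(\cO(1),x)=d/(d-1)$ \cite[\S2]{Ba}.
\end{exmp}

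\begin{exmp}
Bounding $\eps(L;1)$ does not bound $(X,L)$. On $\bP^1\times\bP^1$ the divisors
of type $(1,k)$ all have constant $1$. Double covers of $\bP^2$ with
$L=\cO(1)$ all have volume $2$, while $K_X\cdot L$ is arbitrarily large.
\end{exmp}

\begin{exmp}
In \ref{results}(5) subvarieties cannot be replaced by curves, since
$\eps(L;1)$ may be irrational. See \cite{MMSZ}, which extends an example of
Laface and Ugaglia.
\end{exmp}

\begin{exmp}
In \ref{results}(4) the subvariety has to move. Following
\cite[\S1]{HMX18}, take four general lines in $\bP^2$ and make the weighted
blowup of a node with coprime weights $(p,q)\ne(1,1)$. Let $B$ be the strict
transform of the lines and $E$ the exceptional curve. Then $K_X+B$ is nef and
big, and $(K_X+B)\cdot E=1/pq$.

The sets in \ref{results}(4) do have accumulation points in general. On
$\bP^1$, the coefficients $1/2$, $2/3$, $1-1/k$ give the Seshadri constants
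$1/6-1/k$.
\end{exmp}

\section{The size of a space of functions}

\begin{say}\label{settings}
Special and very general points will be treated together. In both of the
following settings $X$ is smooth and projective of dimension $n$. Each setting
provides a field $k$, a smooth $n$-dimensional $k$-algebra $A$ which is a
domain, and a maximal ideal $\fm$ with residue field $k$. It also provides
\'etale coordinates $z_1,\dots,z_n\in\fm$, with dual derivations $\partial_i$,
and a number $\eps\ge1$.

\smallskip
\emph{Setting} (P). Here $x\in X$, and $L$ is an effective very ample divisor
not containing $x$, with $L-K_X$ ample. We put $k=\bC$,
$A=\cO(X\setminus L)$ and $\eps=\eps(L,x)$, and $\fm$ is the ideal of $x$. The
coordinates are required to satisfy $\partial_i\in H^0(X,T_X(L))$.

\smallskip
\emph{Setting} (G). Here $L$ is a nef and big $\bQ$-divisor with
$\eps=\eps(L;1)\ge1$. Choose an affine open set $U\subset X$ with \'etale
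coordinates $u_i$, and put
$$k=\bC(X),\qquad A=\cO(U)\otimes_{\bC}k,\qquad z_i=u_i\otimes1-1\otimes u_i.$$
Thus $\Spec A$ is the generic fibre of $U\times X\to X$. We let $\fm$ be the
ideal of the diagonal. The $\partial_i$ act on the first factor only.
\end{say}

\begin{lem}\label{normalize}
There is an integer $b=b(n,a)$ such that, for $(X,L,x)$ as in
\ref{results}(2), some member of $|bL|$ gives setting \textup{(P)}.
\end{lem}
\begin{proof}
By Koll\'ar's effective base point freeness \cite{Ko}, a multiple $L'$ of $L$
depending only on $n$ and $a$ is free. Then $K_X+(n+2)L'+(aL-K_X)$ is very
ample \cite[1.8.23]{La}. Write it as $H=b_0L$.

Take a finite projection $X\to\bP^n$ by sections of $H$ which is \'etale at $x$
and sends $x$ to the origin of an affine chart. Let $z_i$ be the coordinates of
this chart, $H_\infty$ the preimage of its complement, and
$R\sim K_X+(n+1)H$ the ramification divisor. Then
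$\partial_i\in H^0(T_X(R))$. For $b=(2a+2n+3)b_0$, the divisor
$$bL-R-H_\infty\ \sim\ K_X+(n+1)H+2(aH-K_X)$$
is free, so it has a member $G$ not containing $x$. Take $R+H_\infty+G$.
\end{proof}

\begin{say}\label{primes}
Let $\fp\subset\fm$ be a prime ideal. Put $w=w(\fp)=\dim A/\fp$, and let
$\mu(\fp)$ be the multiplicity of the local ring $(A/\fp)_\fm$.

In (P), $\fp$ defines a subvariety $W\subset X$ through $x$. In (G), it defines
a subvariety $\cW\subset U\times X$ containing the diagonal, and we let
$W\subset X$ be the fibre of $\cW$ over a general $x\in U$. This fibre is
reduced of pure dimension $w$. The ring $(A/\fp)_\fm$ is also the local ring of
the generic fibre of $\cW\to U$ at its diagonal point. Hence
$\mu(\fp)=\mult_xW$ in both settings. Put
$$d(\fp)=L^w\cdot W,\qquad
\rho(\fp)=\bigl(d(\fp)/\mu(\fp)\bigr)^{1/w}\quad(w>0).$$
By \eqref{basic} we have $\rho(\fp)\ge\eps$. In particular
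$d(\fp)\ge\mu(\fp)$, and this holds for $\fp=\fm$ too. Moreover
\begin{equation}\label{inf}
\eps=\inf\{\rho(\fq)\mid \fq\subset\fm,\ w(\fq)=1\}.
\end{equation}
In (P) this is the definition. In (G), let $\tau>\eps$. The pointed curves
$(C,x)$ with $L\cdot C<\tau\mult_xC$ form countably many families, so in one of
them the point $x$ sweeps out a dense subset of $X$. Cut this family down until
it is generically finite over $X$. The closure of the union of the curves
$\{x\}\times C$ then gives a prime $\fq$ with $\rho(\fq)<\tau$.
\end{say}

\begin{defn}
For real $t\ge0$ we regard $H^0(tL)=H^0(X,\lfloor tL\rfloor)$ as a subspace of
$\bC(X)$. Let $V\subset A$ be a $k$-subspace, possibly of infinite dimension.
Its \emph{size} $h(V)\in[0,\infty]$ is defined as follows.

In (P), $h(V)$ is the least integer $t\ge0$ with $V\subset H^0(tL)$.

In (G), consider the tensor power over $k$,
$$V^{\otimes N}\subset A^{\otimes N}=\cO(U^N)\otimes_\bC k.$$
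We say that it is \emph{spanned in degree $t$} if it is spanned over $k$ by
elements of $\cO(U^N)\otimes_\bC H^0(tL)$. Then $h(V)$ is the infimum of the
$\lambda\ge0$ for which there is $c\ge0$ such that $V^{\otimes N}$ is spanned
in degree $N\lambda+c$ for all $N$.
\end{defn}

\begin{say}\label{spanned}
We write $VV'$ for the span of the products, and $V^0=k$. Since $L$ is big,
there is $t_0$ with $H^0(tL)\ne0$ for all $t\ge t_0$. So in (G) a space spanned
in degree $t$ is spanned in every degree $\ge t+t_0$.

Consequently, if $\lambda>h(V)$ is rational and $N$ is large and divisible,
then $V^N$ is spanned by sections of $N\lambda L$. These are sections on $X$ in
(P), and on $U\times X$ in (G).
\end{say}

\begin{lem}\label{operations}
\begin{enumerate}
\item $h(V+V')\le\max(h(V),h(V'))$.
\item Let $\Phi(f_1,\dots,f_r)$ be a $\bC$-linear combination of products
$\partial^{\alpha_1}f_1\cdots\partial^{\alpha_r}f_r$ with
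$\sum|\alpha_i|\le j$. Let $\Phi(V_1,\dots,V_r)$ be the span of its values for
$f_i\in V_i$. Then
$$h(\Phi(V_1,\dots,V_r))\le\sum h(V_i)+2j.$$
In particular, $h(VV')\le h(V)+h(V')$.
\end{enumerate}
\end{lem}
\begin{proof}
In (P) it suffices to note that $\partial_i$ maps $H^0(tL)$ to $H^0((t+2)L)$
for integers $t\ge 0$.

In (G), $(V+V')^{\otimes N}$ is a sum of spaces obtained from
$V^{\otimes i}\otimes V'^{\otimes(N-i)}$ by permuting the factors. This gives
(1). The map $\Phi$ is the $k$-linear extension of a $\bC$-linear map
$\cO(U^r)\to\cO(U)$. Its $N$-th tensor power therefore preserves degrees, and
it maps $\bigotimes_iV_i^{\otimes N}$ onto $\Phi(V_1,\dots,V_r)^{\otimes N}$.
This gives (2).
\end{proof}

\begin{thm}\label{multiplier}
Let $V\ne0$ have finite size, and let $c>0$ be rational. Then the ideal
$J=\cJ((VA)^c)$ is generated by a subspace of size at most $c\,h(V)+n+2$.
\end{thm}
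\begin{proof}
In (P), put $t=h(V)$. Apply \ref{known}(1) to the base ideal of
$V\subset H^0(tL)$, with $H=L$ and $D=(\lfloor ct\rfloor+2)L-K_X$.

In (G) we show that $h(J)\le c\,h(V)$. Take a rational $\lambda>h(V)$. By
\ref{spanned}, some $V^{N_0}$ is spanned by sections of the integral divisor
$N_0\lambda L$ on $U\times X$. Let $\fb$ be the ideal sheaf they generate, and
let $\fb_N$ be the product of its $N$ pullbacks to $U^N\times X$. The ideal
$\fb_N$ is generated by sections of $NN_0\lambda L$. Fix a very ample divisor
$H$ on $X$. Whenever $Nc\lambda L$ is integral, \ref{known}(1) shows that
$$\cJ\bigl(\fb_N^{\,c/N_0}\bigr)\otimes\cO\bigl(Nc\lambda L+K_X+(n+1)H\bigr)$$
is globally generated on $U^N\times X$. On the generic fibre over $X$, this
multiplier ideal is $J^{\otimes N}$ by \ref{known}(2).

Since $L$ is big, there is $b$, independent of $N$, such that $bL-K_X-(n+1)H$
has a nonzero section. Hence the ideal $J^{\otimes N}$ is generated by elements
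of $\cO(U^N)\otimes H^0((Nc\lambda+b)L)$. This space is an $\cO(U^N)$-module,
so $J^{\otimes N}$ is spanned in degree $Nc\lambda+b$.

The ideal $J$ is finitely generated, so it is itself spanned in some degree.
After increasing $b$, the conclusion therefore holds for all $N$. Thus
$h(J)\le c\lambda$.
\end{proof}

\begin{say}
For a prime $\fp\subsetneq\fm$ and $s\in A\setminus\fp$, let $e(s,\fp)$ be the
multiplicity of the local ring $(A/(\fp,s))_\fm$. It is zero if $s\notin\fm$.
\end{say}

\begin{lem}\label{sections}
Let $\fp\subsetneq\fm$ be a prime.
\begin{enumerate}
\item If $V\not\subset\fp$ and $\lambda>h(V)$, there are $N\in\bN$ and
$s\in V^N\setminus\fp$ with $e(s,\fp)\le N\lambda\,d(\fp)$.
\item If $w(\fp)=1$, $V\not\subset\fp$ and $V\subset\fp+\fm^q$, then
$q\le h(V)\rho(\fp)$.
\item If $0<t<\rho(\fp)$, there are $l,q\in\bN$ with $q\ge tl$ and an element
$\sigma\in(\fp+\fm^q)\setminus\fp$ with $h(k\sigma)\le l$.
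\end{enumerate}
\end{lem}
\begin{proof}
(1) We may take $\lambda$ rational. By \ref{spanned} there is a section
$s\in V^N\setminus\fp$ of $N\lambda L$. It cuts on $W$ an effective cycle of
degree $N\lambda\,d(\fp)$. Let $\fp_i\subset\fm$ be the minimal primes over
$(\fp,s)$, and $a_i$ the corresponding lengths. As $L$ is nef,
$$e(s,\fp)=\sum a_i\mu(\fp_i)\le\sum a_i\,d(\fp_i)\le N\lambda\,d(\fp).$$

(2) The element $s$ of (1) lies in $\fp+\fm^{Nq}$, so
$e(s,\fp)\ge Nq\,\mu(\fp)$.

(3) In (P), the image of $H^0(lL)$ in $H^0(W,lL)$ has dimension asymptotic to
$d(\fp)l^w/w!$. Vanishing to order $q=\lceil tl\rceil$ at $x$ imposes
asymptotically at most $\mu(\fp)t^wl^w/w!$ conditions, which is fewer.

In (G), write $L\sim_\bQ L'+E$ with $E$ effective and $L'$ ample, so close to
$L$ that $L'^w\cdot W>t^w\mu(\fp)$. Make the same count for $L'$ on the generic
fibre of $\cW\to U$. Then clear the denominators coming from $U$, and multiply
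by an equation of $lE$.
\end{proof}

\section{A bound for the multiplicity}

\begin{say}
B\'ezout's theorem bounds the degree of a subvariety with equations of small
size, but the bound involves $L^n$. The next lemma avoids $L^n$. We find that
the Jacobian of the equations has small order on many sheets of the subvariety.
These sheets are then determined by Taylor polynomials of small degree.
\end{say}

\begin{lem}\label{multiplicity}
Let $\fp\subsetneq\fm$ be a prime. Suppose that $V\subset\fp$ generates
$\fp A_\fp$ and that $h(V)\le\lambda$, where $\lambda\ge1$. Then
$$\mu(\fp)\le2\bigl(13n\lambda\,\rho(\fp)^n\bigr)^n.$$
\end{lem}
\begin{proof}
Write $w$, $\mu$, $\rho$ for the invariants of $\fp$. Put $r=n-w$,
$S=(A/\fp)_\fm$ and $b=6n\lambda\rho^w$. We may assume $r>0$.

\setcounter{step}{0}
\begin{step}
Make a general $\bC$-linear change of coordinates. This does not affect
\ref{operations}. Since $GL_n(\bC)$ is Zariski dense in $GL_n$ over $k$, the
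elements $z_{r+1},\dots,z_n$ now generate a reduction of the maximal ideal of
$S$. They also form a transcendence basis of the fraction field of $S$. So for
$$\Phi(f_1,\dots,f_r)=\det(\partial_jf_i)_{i,j\le r}$$
the space $V'=\Phi(V,\dots,V)$ is not contained in $\fp$. Its size is at most
$r\lambda+2r<3n\lambda$. By \ref{sections}(1) there is
$s\in V'^N\setminus\fp$ with
$$e(s,\fp)\le Nb\mu/2.$$
If $s\in\fm$, change $z_{r+1},\dots,z_n$ linearly among themselves so that
$z_{r+2},\dots,z_n$ generate a reduction of the maximal ideal of $S/(s)$. This
leaves $\Phi$ unchanged. Put $t=z_{r+1}$.
\end{step}

\begin{step}
Let $\sum n_j\Gamma_j$ be the one-dimensional intersection cycle cut on
$\Spec\widehat S$ by $z_{r+2}=\dots=z_n=0$. The element $s$ vanishes on no
$\Gamma_j$, and the associativity formula for multiplicities gives
$$\sum n_j\operatorname{ord}_{\Gamma_j}t=\mu,\qquad
\sum n_j\operatorname{ord}_{\Gamma_j}s=e(s,\fp).$$
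For each $j$, some $\Phi(f_1,\dots,f_r)$ with $f_i\in V$ is nonzero on
$\Gamma_j$. Then $f_1,\dots,f_r,z_{r+2},\dots,z_n$ are regular parameters of
$k[[z]]$ at the generic point of $\Gamma_j$. Hence $n_j=1$.

Let $\Omega$ be an algebraic closure of $k((t))$, with the valuation $v$ such
that $v(t)=1$. The curves $\Gamma_j$ give exactly $\mu$ distinct points
$a=(a_1,\dots,a_r)\in\Omega^r$. They satisfy $v(a_i)\ge1$, because $t$
generates a reduction of the maximal ideal of each $\Gamma_j$. Also
$\sum_av(s(a))=e(s,\fp)$. So at least $\mu/2$ of these points have
$v(s(a))\le Nb$. Call them \emph{good}.

Since $s\in V'^N$, for each good $a$ there is a tuple $f=(f_1,\dots,f_r)$ in $V$
with $v(\Phi(f)(a))\le b$. This is an open condition on tuples in any
finite-dimensional subspace of $V$. So one tuple $f$ works for all good points.
\end{step}

\begin{step}
Set $z_{r+2}=\dots=z_n=0$ in $f$. We obtain $r$ power series in
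$z_1,\dots,z_r,t$ which vanish at the points $a$. Let $a\ne a'$ be good, and
put $\nu=\min_i v(a_i-a_i')$. Taylor's formula at $a$ and Cramer's rule give
$\nu\ge2\nu-b$. Hence $\nu\le b$.

Let $f^*$ be the Taylor polynomial of $f$ of degree $D=\lceil2b\rceil$. At a
good point $a$ we have $v(f_i^*(a))>2b$, while the Jacobian determinant of
$f^*$ has valuation at most $b$. By Hensel's lemma, $f^*$ has a simple zero
$a^*\in\Omega^r$ with $v(a_i^*-a_i)>b$ for all $i$. By the previous paragraph,
distinct good points give distinct zeros.

B\'ezout's theorem now yields $\mu/2\le D^r$, and $D\le13n\lambda\rho^n$.
\end{step}
\end{proof}

\section{Boundedness for almost extremal subvarieties}

\begin{say}
Fix a prime $\fq\subset\fm$ with $w(\fq)=1$, and put $\tau=\rho(\fq)\ge1$. For
a subspace $V\subset\fq$, let $\dim_\fq V$ be the largest $w(\fp)$ among the
minimal primes $\fp$ over $VA$ which are contained in $\fq$. It is at least
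$1$.
\end{say}

\begin{lem}\label{descent}
Let $\lambda\ge1$, $0<\delta\le1$ and $1\le w\le n$. Let $V\subset\fq$ satisfy
$h(V)\le\lambda$ and $\dim_\fq V\le w$. Then at least one of the following
holds.
\begin{enumerate}
\item There is a prime $\fp\subset\fq$ with $w(\fp)=w$ and
$\rho(\fp)\le\tau+\delta$, such that $\fp A_\fp$ is generated by a subspace of
$\fp$ of size at most $4n\lambda$.
\item There is $V'\subset\fq$ with $\dim_\fq V'<w$ and
$h(V')\le12n^3\lambda\tau/\delta$.
\end{enumerate}
\end{lem}
\begin{proof}
Put $r=n-w$ and $\Lambda=4n\lambda$. Call a prime $\fp\subset\fq$ a
\emph{top component} if it contains $V$ and $w(\fp)=w$. There are finitely many
of these.

\setcounter{step}{0}
\begin{step}
We make the top components generically reduced. Let $\fp\ne0$ be one of them,
and let $c\le n$ be the log canonical threshold of the $\fp$-primary ideal
$VA_\fp$. The multiplier ideal at the threshold is proper and radical, so
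$\cJ((VA)^c)A_\fp=\fp A_\fp$. In particular $\cJ((VA)^c)\subset\fq$.

For each such $\fp$, add to $V$ the space of generators given by
\ref{multiplier}. By \ref{operations}(1), the enlarged space $V\subset\fq$ has
size at most $n\lambda+n+2\le\Lambda$. Now $VA_\fp=\fp A_\fp$ for every
remaining top component. If none remains, (2) holds.
\end{step}

\begin{step}
Let $V_1$ be the span of all $r\times r$ Jacobian minors of $r$-tuples in $V$,
with $V_1=k$ if $r=0$. It lies in no top component, and
$h(V_1)\le r\Lambda+2r\le n\Lambda$. If $V_1\subset\fq$, then (2) holds with
$V'=V+V_1$.

Otherwise, after renumbering the coordinates, there are $f_1,\dots,f_r\in V$
with $\det(\partial_jf_i)_{i,j\le r}\notin\fq$. They generate a prime of height
$r$ in $A_\fq$. So there is a unique top component $\fp$, and
$$VA_\fq=(f_1,\dots,f_r)A_\fq=\fp A_\fq.$$
The local ring $S=A_\fq/\fp A_\fq$ is regular of dimension $w-1$.

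If $\rho(\fp)\le\tau+\delta$, then (1) holds. Assume not. By \ref{sections}(3)
there is $\sigma\in(\fp+\fm^q)\setminus\fp$ with $h(k\sigma)\le l$ and
$q\ge(\tau+\delta)l$. Let $j$ be the order of $\sigma$ in the local ring $S$.
\end{step}

\begin{step}
We bound $j$ from below. For $i>r$ and a tuple $g=(g_1,\dots,g_r)$ in $V$, let
$\theta_{i,g}(u)$ be the Jacobian determinant of $(g_1,\dots,g_r,u)$ with
respect to $(z_1,\dots,z_r,z_i)$. This is a derivation of $A$. It preserves
$\fp$, since any $r+1$ elements of $\fp$ have dependent differentials modulo
$\fp$.

Let $E_0=k\sigma$, and let $E_{\nu+1}$ be the span of all the spaces
$\theta_{i,g}(E_\nu)$. Since $r\Lambda+2(r+1)\le n\Lambda$,
lemma~\ref{operations} gives
$$h(E_j)\le l+jn\Lambda,\qquad E_j\subset\fp+\fm^{\max(q-j,0)}.$$
The derivations $\theta_{i,f}$ form a basis of $\operatorname{Der}_k(S)$. In
characteristic zero, the order of a nonzero nonunit of $S$ is lowered by
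exactly one by some member of such a basis. Hence $E_j\not\subset\fq$.

Applying \ref{sections}(2) to $\fq$, we get $q-j\le\tau(l+jn\Lambda)$.
Therefore
\begin{equation}\label{order}
\delta l\le2jn\Lambda\tau.
\end{equation}
In particular $j>0$, and so $w\ge2$.
\end{step}

\begin{step}
Put $V_2=V^{\max(rj-1,0)}\sigma^w$ and $J=\cJ((V_2A)^{1/j})$. The ring $A_\fp$
is regular of dimension $r$, and $\sigma$ is a unit in it. Since $(rj-1)/j<r$,
we have $J\not\subset\fp$.

Complete $f_1,\dots,f_r$ to regular parameters of $A_\fq$ by elements
$y_1,\dots,y_{w-1}$. Let $v$ be the monomial valuation with $v(f_i)=j$ and
$v(y_i)=1$. Its log discrepancy is $rj+w-1$. We have $v\ge j$ on $V$, and
$v(\sigma)\ge j$. So $v(V_2A)/j\ge rj-1+w$, which shows that $J\subset\fq$.

By \ref{multiplier} and \eqref{order}, $J$ is generated by a subspace $V_3$ with
$$h(V_3)\le r\Lambda+\frac{wl}{j}+n+2
\le n\Lambda+\frac{2n^2\Lambda\tau}{\delta}
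\le\frac{12n^3\lambda\tau}{\delta}.$$
Thus (2) holds with $V'=V+V_3$.
\end{step}
\end{proof}

\begin{thm}\label{main}
There is a constant $c_0=c_0(n)$ with the following property. In either setting
of \ref{settings}, let $\delta_1,\dots,\delta_n\in(0,1]$. Then there is a prime
$\fp\subset\fm$, with $w=w(\fp)\ge1$, such that
$$\eps\le\rho(\fp)\le\eps+\delta_w,\qquad
\mu(\fp)\le\Bigl(\frac{2\eps}{\delta_{w+1}\cdots\delta_n}\Bigr)^{c_0}.$$
\end{thm}
\begin{proof}
By \eqref{inf}, choose $\fq$ with $\tau\le\eps+\frac12\min\delta_i$. Apply
\ref{descent} for $w=n,n-1,\dots$ with $\delta=\delta_w/2$, starting from $V=0$
and $\lambda_n=1$. As long as alternative (2) occurs, continue with $V'$ and
$\lambda_{w-1}=48n^3\eps\lambda_w/\delta_w$.

Alternative (2) is impossible for $w=1$, so (1) occurs for some $w$. Then
$\rho(\fp)\le\eps+\delta_w\le2\eps$, and \ref{multiplicity} gives
$\mu(\fp)\le2\bigl(52n^2\lambda_w(2\eps)^n\bigr)^n$. This is a bound of the
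required form.
\end{proof}

\section{The chain condition for Cartier divisors}

\begin{say}
The bound for $\mu(\fp)$ in theorem~\ref{main} does not involve the tolerance
$\delta_w$. So the tolerances can be chosen one at a time, in order of
decreasing dimension.
\end{say}

\begin{lem}\label{gap}
Fix $n$, a real number $e>0$ and a D.C.C. set $\mathcal D$ of positive reals.
There are $\eta>0$ and $M$ with the following property. Suppose that, in either
setting, $d(\fp)\in\mathcal D$ for all primes $\fp\subsetneq\fm$, and that
$e\le\eps\le e+\eta$. Then $\eps=e$, and some prime has $\rho(\fp)=e$ and
$\mu(\fp)\le M$.
\end{lem}
\begin{proof}
For $w=n,n-1,\dots,1$ in turn, put
$$M_w=\Bigl(\frac{2(e+1)}{\delta_{w+1}\cdots\delta_n}\Bigr)^{c_0}$$
and choose $\delta_w\in(0,1]$ so that the D.C.C. set
$$\{(d/\mu)^{1/w}\mid d\in\mathcal D,\ \mu\in\bN,\ \mu\le M_w\}$$
misses $(e,e+2\delta_w]$. Let $\eta=\min\delta_w$ and $M=\max M_w$.

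The prime given by \ref{main} has $\mu(\fp)\le M_w$ and
$e\le\eps\le\rho(\fp)\le e+2\delta_w$. Hence $\rho(\fp)=\eps=e$.
\end{proof}

\begin{say}\label{rescale}
For the rest of this section, $\mathcal S$ is one of the sets $\mathcal S(n)$
and $\mathcal S(n,a)$. Constants may depend on $n$, and in the second case on
$a$.

In the first case we pass to a resolution and multiply $L$ by $n$, which gives
setting (G). In the second case we multiply $L$ by the integer $b$ of
\ref{normalize}, which gives setting (P). Either way $\mathcal S$ is multiplied
by a fixed integer, and all the degrees $d(\fp)$ are positive integers. We make
this change in each of the following proofs.
\end{say}

\begin{thm}\label{dcc}
The set $\mathcal S$ satisfies the D.C.C. For each $e\in\mathcal S$, every
Seshadri constant equal to $e$ in the class under consideration is computed by a
subvariety whose multiplicity and degree are bounded in terms of $e$.
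\end{thm}
\begin{proof}
Apply \ref{gap} with $\mathcal D=\bN$. It shows that no sequence in
$\mathcal S$ decreases strictly to a limit. If $\eps=e$, take a component
through $x$ of the cycle $W$ attached to $\fp$. Its multiplicity is at most $M$
and its degree is at most $Me^w$.
\end{proof}

\begin{thm}\label{effective}
There is a computable constant $c$ with the following property. Let
$e=(p/q)^{1/i}$, where $p,q\in\bN$ and $1\le i\le n$. Then
$$\mathcal S\cap\bigl(e,\ e+(2pq)^{-c}\bigr]=\emptyset.$$
If $e\in\mathcal S$, the multiplicity in \ref{dcc} can be bounded by $(2pq)^c$.
\end{thm}
\begin{proof}
We make the choices in the proof of \ref{gap} explicit. Suppose that
$\rho=(d/\mu)^{1/w}$ lies in $(e,e+2]$, with $d,\mu\in\bN$ and $\mu\le M_w$.
Then
$$(M_wq)^{-n}\le\rho^{wi}-e^{wi}\le n^2(e+2)^{n^2}(\rho-e).$$
So we may take $1/\delta_w=3n^2(e+2)^{n^2}(M_wq)^n$. By descending induction on
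$w$, all the $M_w$ and $1/\delta_w$ are bounded by a fixed power of $2pq$. The
rescaling in \ref{rescale} only changes the exponent.
\end{proof}

\begin{say}
For $Z\subset\mathbb R$, let $Z^{(0)}$ be the closure of $Z$, and let
$Z^{(j+1)}$ be the set of accumulation points of $Z^{(j)}$.
\end{say}

\begin{thm}\label{accumulation}
If $e\in\mathcal S^{(j)}$, then $e^i\in\bQ$ for some $i$ with $j<i\le n$. In
particular $\mathcal S^{(n)}=\emptyset$, and the closure of $\mathcal S$ is
well ordered of type at most $\omega^n$.
\end{thm}
\begin{proof}
Fix $T>1$. Given $\delta_{w+1},\dots,\delta_n\in(0,1]$, where $w\ge1$, let $F_w$
be the set of the numbers $(d/\mu)^{1/w}$ with $d,\mu\in\bN$ and
$\mu\le\bigl(2T/(\delta_{w+1}\cdots\delta_n)\bigr)^{c_0}$. It is closed and
discrete. For $w\ge0$ put
$$Z_w(\delta_{w+1},\dots,\delta_n)=
\{\eps\in\mathcal S\cap[1,T]\mid
\operatorname{dist}(\eps,F_i)>\delta_i\text{ for all }i>w\}.$$
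We claim that each $e\in Z_w^{(j)}$ has $e^i\in\bQ$ for some $i$ with
$j<i\le w$. In particular, $Z_w^{(w)}$ is empty.

The claim holds for $w=0$, since $Z_0=\emptyset$ by \ref{main}. Let $w>0$. Near
a point $e\notin F_w$, the set $Z_w$ coincides with $Z_{w-1}$ for small
$\delta_w$. By induction the claim holds at such points, and
$Z_w^{(w-1)}\subset F_w$. Hence $Z_w^{(w)}=\emptyset$. For a point of
$Z_w^{(j)}\cap F_w$ we therefore have $j<w$, and we can take $i=w$.

The case $w=n$ proves the first assertion, as $T$ is arbitrary. The closure of
$\mathcal S$ is well ordered by \ref{dcc}. If it had an element in position
$\omega^n$, this element would belong to $\mathcal S^{(n)}$.
\end{proof}

\section{The chain condition for log canonical divisors}\label{lc section}

\begin{say}
For $L=K_X+B$ the degrees $d(\fp)$ are no longer integers. To apply \ref{gap},
we have to show that they lie in a D.C.C. set.
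\end{say}

\begin{defn}\label{degree}
A \emph{covering family} on a normal projective variety $X$ is an irreducible
family of subvarieties of some dimension $w\ge1$ whose union is dense. We denote
a very general member, and its strict transforms, by $W$. The case $W=X$ is
allowed.

Let $D$ be a big $\bQ$-divisor. Let $M_l$ be the mobile part of
$|\lfloor lD\rfloor|$, taken on a model on which it is free. Put
$$\deg(D,W)=\sup_l\ l^{-w}M_l^w\cdot W.$$
\end{defn}

\begin{say}\label{monotone}
If $M$ and $M'$ are nef and $M'-M$ is effective, then
$M^w\cdot W\le M'^w\cdot W$. It follows that $\deg(D,W)$ is homogeneous of
degree $w$, and that it depends monotonically on the spaces of sections of the
divisible multiples of $D$. For nef and big $D$ it equals $D^w\cdot W$, by
Kodaira's lemma. If $D'-D$ is pseudo-effective, then $(1+\eta)D'-D$ is big for
all $\eta>0$, and so $\deg(D,W)\le\deg(D',W)$.
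\end{say}

\begin{thm}\label{degrees}
Fix $n$ and a D.C.C. set $\cC\subset[0,1]\cap\bQ$. Let $(X,B)$ range over the
projective log canonical pairs of dimension $n$ with coefficients in $\cC$ and
$K_X+B$ big, and let $W$ range over the covering families on $X$. Then the
numbers $\deg(K_X+B,W)$ form a D.C.C. set.
\end{thm}

\begin{say}\label{hmx}
Besides the existence of good minimal models and log canonical models for klt
pairs of general type \cite{BCHM}, the proof uses the following results. The
pairs $(X,B)$ are as in the theorem, and $L=K_X+B$.
\begin{enumerate}
\item There is $m=m(n,\cC)$ such that $|\lfloor mL\rfloor|$ is birational
\cite[1.3]{HMX14}. In particular $\eps(L;1)\ge1/m$ if $L$ is nef.
\item The pairs of bounded volume are log birationally bounded, by (1) and
\cite[3.1]{HMX13}; see also \cite[\S1]{HMX18}. That is, each $X$ is birational
to a fibre $Z_t$ of one projective family $(\mathcal Z,D)\to T$ of finite type,
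in such a way that the reduced divisor $D_t$ contains the strict transform of
$B$ and all divisors of $Z_t$ exceptional over $X$.
\item Let $(X,B)$ be klt. Let $F\subsetneq X$ be a general member of a covering
family, with normalization $F^\nu$. Let $\Delta\ge0$ be $\bQ$-Cartier. Assume
that $(X,B+\Delta)$ is log canonical at the generic point of $F$ and has a
unique non-klt place with centre $F$. Then there is a boundary $\Theta$ on
$F^\nu$, with coefficients in a D.C.C. set of rationals depending only on $n$
and $\cC$, such that
$$(L+\Delta)|_{F^\nu}-(K_{F^\nu}+\Theta)\qquad\text{and}\qquad
K_Y+\Psi-L|_Y$$
are pseudo-effective. Here $Y$ is a log resolution of $(F^\nu,\Theta)$, and
$\Psi$ is the strict transform of $\Theta$ plus the reduced exceptional divisor
\cite[4.2]{HMX14}.
\item Let $(\mathcal Y,\Gamma)$ be projective and log smooth over a smooth
variety $T$, with $\Gamma$ a rational boundary. If one fibre has a good minimal
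model and $l\Gamma$ is integral, then every section of $l(K_{Y_t}+\Gamma_t)$
extends over a neighbourhood of $t$ \cite[1.4]{HMX18}.
\item Let $x\in X$ be very general, and let $\operatorname{Bs}_t$ be the common
zero set of the sections of all Cartier multiples $lL$ which have multiplicity
$>lt$ at $x$. A section of $lL$ with multiplicity $p$ at $x$ has multiplicity
at least $p-lt$ along every component of $\operatorname{Bs}_t$ through $x$.
This is the differentiation lemma of \cite{EKL}, in the form \cite[2.18]{AI}.
\end{enumerate}
We also need the following variant of Maclagan's theorem \cite{Ma}.
\end{say}

\begin{lem}\label{wqo}
Let $P$ be a finite product of well-ordered sets, with the product order. Every
infinite sequence of finitely generated upper sets of $P$ has an infinite
subsequence which is nonincreasing under inclusion.
\end{lem}
\begin{proof}
Call a product of initial segments a box. The complement of a finitely generated
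upper set is a finite union of boxes. The boxes are well-quasi-ordered by
inclusion, since they again form a finite product of well-ordered sets. By
Higman's lemma \cite{Hi}, so are their finite unions.
\end{proof}

\begin{proof}[Proof of theorem~\ref{degrees}]
We use induction on $n$, for all $\cC$ at once. Suppose that
$d_s=\deg(K_{X_s}+B_s,W_s)$ is strictly decreasing. We may assume that
$w=\dim W_s$ is constant.

Replace $(X_s,B_s)$ by a log resolution, giving the exceptional divisors
coefficient $1$. This does not change $d_s$. By \ref{monotone},
$\deg(K_{X_s}+(1-\eta)B_s,W_s)$ tends to $d_s$ as $\eta\to0$. So we may multiply
$B_s$ by $1-\eta_s$, where the rational numbers $\eta_s$ decrease to $0$ fast
enough. The degrees still decrease strictly, and the coefficients still lie in
a D.C.C. set, which we again call $\cC$. Finally we pass to the log canonical
models.

Thus we may assume that $(X_s,B_s)$ is klt, that $L_s=K_{X_s}+B_s$ is ample, and
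that $d_s=L_s^w\cdot W_s$. After passing to a subsequence, there are two cases.

\begin{case}
$L_s^n\to\infty$. Then $w<n$.

Put $\tau=m^{w-1}d_1$. We fix a large $s$ and omit it from the notation. Let
$y\in X$ be very general, and let $W$ be a member of degree $d$ through $y$. A
section of $lL$ with multiplicity $>l\tau$ at $y$ vanishes on $W$. Indeed, it
would otherwise cut on $W$ a cycle violating \eqref{basic}.

Put $u=(L^n)^{1/n}/(n+1)$. We may assume $u>\tau$. For very general $x$, the
sets $\operatorname{Bs}_u\subset\dots\subset\operatorname{Bs}_{nu}$ are proper
subsets of $X$, and they contain a member $W\ni x$. Choose an increasing chain
of their components containing $W$. These $n$ components have dimensions
between $1$ and $n-1$, so two consecutive ones coincide. Let $F\ni x$ be this
common component of $\operatorname{Bs}_{iu}$ and $\operatorname{Bs}_{(i+1)u}$.

For large and divisible $l$, let $\fb$ be the base ideal of the sections of $lL$
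with multiplicity $>l(i+1)u$ at $x$. Then $F$ is a component of the zero set of
$\fb$, and $\fb$ has order at least $lu$ along $F$ by \ref{hmx}(5). This has two
consequences.

First, a very general point $y\in F$ is very general in $X$, because $x\in F$.
So a member of degree $d$ passes through $y$. It lies in the zero set of $\fb$,
hence in $F$. Therefore $F$ has a covering family $W'$ with $L^w\cdot W'=d$.

Second, the log canonical threshold of $\fb$ at the generic point of $F$ is at
most $n/(lu)$. Take general sections of $\fb\otimes\cO(lL)$ and apply the usual
tie-breaking. We obtain $\Delta\sim_\bQ\delta L$ with $\delta\le(n+1)/u$ which
satisfies the assumptions of \ref{hmx}(3). Note that $F$ is a general member of
a covering family, since it passes through a very general point.

Let $(Y,\Psi)$ be as in \ref{hmx}(3). Sections of multiples of $K_Y+\Psi$ are
sections of the same multiples of $K_{F^\nu}+\Theta$. So \ref{monotone} gives
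$$d\ \le\ \deg(K_Y+\Psi,W')\ \le\ (1+\delta)^wd.$$
As $s\to\infty$ we have $\delta\to0$. The middle terms thus converge to
$\lim d_s$ and are strictly larger than this limit. Since $\dim Y<n$, this
contradicts the induction hypothesis.
\end{case}

\begin{case}
$L_s^n$ is bounded.

\setcounter{step}{0}
\begin{step}
Take $(\mathcal Z,D)\to T$ as in \ref{hmx}(2), with $X_s$ birational to
$Z_{t_s}$. We pass to a subsequence and replace $T$ by a minimal closed subset
containing infinitely many terms $t_s$. After shrinking, resolving and making a
finite base change, we may assume the following. The variety $T$ is smooth and
irreducible. The pair $(\mathcal Z,D)$ is log smooth over $T$, and its strata
have irreducible fibres. Every nonempty open subset of $T$ contains all but
finitely many terms $t_s$.

A divisor over $Z_t$ with log discrepancy $0$ for $(Z_t,D_t)$ will be called
\emph{toroidal}. It is a monomial valuation $v$, given by a stratum of some
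codimension $r$ and a primitive vector in $\bN^r$. These data do not depend
on~$t$.

Let $\Sigma_s$ be the finite set of pairs $(v,b)$, where $v$ is toroidal and is
a prime divisor on $X_s$, and $b\in\cC\cup\{0\}$ is its coefficient in $B_s$.
For all $t\in T$ put
$$R_{s,l}(t)=\{\omega\in H^0(Z_t,l(K_{Z_t}+D_t))\mid
v(\omega)\ge l(1-b)\text{ for all }(v,b)\in\Sigma_s\}.$$
A divisor which is not toroidal has log discrepancy at least $1$, so the
pluricanonical forms $\omega$ have no pole along it. Hence
$R_{s,l}(t_s)\subset H^0(X_s,lL_s)$. The reverse inclusion holds by the choice
of $D$, because $(X_s,B_s)$ is log canonical.
\end{step}

\begin{step}
If $v\le v'$ belong to the same stratum and $b\le b'$, then the condition
imposed by $(v,b)$ implies the one imposed by $(v',b')$. For each stratum, apply
\ref{wqo} to the upper sets of $\bN^r\times(\cC\cup\{0\})$ generated by the
$\Sigma_s$. After passing to a subsequence we get
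\begin{equation}\label{nested}
R_{s,l}(t)\subset R_{s',l}(t)\qquad\text{for all }s<s'\text{ and all }l,\ t.
\end{equation}
\end{step}

\begin{step}
The sections of $lL_1$ extend in the family. To see this, let
$\mathcal Y\to\mathcal Z$ be a sequence of blowups of strata which extracts the
divisors in $\Sigma_1$. For a toroidal divisor $E_v$ on $\mathcal Y$, let
$a_v>0$ be its log discrepancy for $(X_1,B_1)$. Put
$\Gamma=\sum\max(1-a_v,0)E_v$. For divisible $l$ we have
$$H^0(Y_t,l(K_{Y_t}+\Gamma_t))\subset R_{1,l}(t),$$
with equality at $t=t_1$. The fibre over $t_1$ is klt of general type. By
\ref{hmx}(4), every section of $lL_1$ extends to a family of elements of
$R_{1,l}(t)$ near $t_1$.

In particular $K_{\mathcal Y}+\Gamma$ is big over $T$. Let $H$ be a relatively
very ample divisor on $\mathcal Z$. For some $l$, the divisor
$l(K_{Y_t}+\Gamma_t)-H$ has a section for all $t$ in a nonempty open set. By
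\eqref{nested} and \ref{monotone}, $H^w\cdot W_s\le l^wd_s\le l^wd_1$ for
large $s$.
\end{step}

\begin{step}
For each $s$ fix a very general member $W_s\subset Z_{t_s}$. By Step 3, these
subvarieties form a bounded family. Replace $T$ by a suitable subvariety of the
relative Hilbert scheme, pass to a subsequence and renumber. We keep all the
properties above, and in addition $W_s$ is the fibre over $t_s$ of a flat family
$\cW\subset\mathcal Z$ with integral fibres.

Take $l$ large and divisible. Then $w+1$ general sections of $lL_1$ define a
generically finite map $W_1\dashrightarrow\bP^w$ of degree $l^wd_1$. Extend
these sections as in Step 3. Over a general point of $\bP^w\times\{t_1\}$, the
resulting map $\cW\dashrightarrow\bP^w\times T$ is defined and \'etale at
$l^wd_1$ points. So on the fibres over a nonempty open subset of $T$ it has
degree at least $l^wd_1$.

For large $s$ the point $t_s$ lies in this open set. By \eqref{nested}, the
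extended sections belong to $H^0(X_s,lL_s)$. Hence $d_s\ge d_1$, a
contradiction.
\end{step}
\end{case}
\end{proof}

\begin{cor}\label{lc seshadri}
For the pairs of theorem~\ref{degrees} with $K_X+B$ nef, the numbers
$\eps(K_X+B;1)$ form a D.C.C. set. If such a number equals $e$, it is computed
by a subvariety whose multiplicity and degree are bounded in terms of $n$, $\cC$
and $e$.
\end{cor}
\begin{proof}
Let $L$ be the pullback of $m(K_X+B)$ to a resolution. By \ref{hmx}(1) we are in
setting (G). The components of the cycle $W$ attached to a prime
$\fp\subsetneq\fm$ move in covering families. By \ref{degrees}, $d(\fp)$ is a
finite sum of elements of a fixed D.C.C. set of positive numbers. Such sums
again form a D.C.C. set. Now apply \ref{gap}, as in the proof of \ref{dcc}.
\end{proof}

\section{Final remarks and questions}

\begin{say}
Ein and Lazarsfeld conjectured that $\eps(L;1)\ge1$ for every ample Cartier
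divisor $L$. Our results do not decide this. They show that the infimum of
$\eps(L;1)$ is attained in each dimension. They also give a computable
$\eta_n>0$ such that $\eps(L;1)>1$ implies $\eps(L;1)>1+\eta_n$.
\end{say}

\begin{say}
Theorem~\ref{accumulation} is only an upper bound, and we have not determined
the order type of $\mathcal S(n)$. It would be interesting to know whether the
multiplicity in \ref{dcc} can be bounded, at very general points, in terms of
$n$ and an upper bound for $e$. This would make $\mathcal S(n)$ discrete.
\end{say}

\begin{say}
The constants for Cartier divisors are computable from the proofs. The bounds in
section~\ref{lc section} come from passing to subsequences, and our argument
gives no explicit values for them.
\end{say}

\end{document}
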